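\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Pf}{\noindent{\em Proof.} }
\newcommand{\Rk}{\medskip\noindent{\em Remark.} }
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\medskip}
\newcommand{\pt}{\partial}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\Trs}{{\rm Tr}_s}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{\sc Analytic Torsion and R-Torsion for Rough Metrics and Rough Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much regularity the Cheeger-M\"uller theorem requires. On a compact manifold of dimension $n\ge3$, the analytic torsion exists and is related to the R-torsion as in the smooth case, provided the metric is of class $C^\alpha$ with $\alpha>2-1/\lceil n/2\rceil$ and the boundary is of class $C^{1,\gamma}$ with $\gamma>1-1/n$. Neither the curvature nor the second fundamental form need exist pointwise. Both exponents are optimal. Just below them we construct metrics on every closed odd dimensional manifold, and domains in $\R^n$, whose analytic torsion is well defined and violates the formula.
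\end{abstract}

\section{Introduction}

Ray and Singer \cite{rs} defined the analytic torsion $T$ from the spectrum of the Hodge Laplacian and conjectured that, on a closed manifold, it equals the Reidemeister torsion $\tau$. Cheeger \cite{c} and M\"uller \cite{mu1} proved this. Non-unitary coefficients were later treated by M\"uller \cite{mu2} and Bismut-Zhang \cite{bz}.

A boundary produces a defect. For a product collar it is a multiple of $\chi(\pt M)$, by L\"uck \cite{l} and Vishik \cite{v}. Dai and Fang \cite{df} removed the product assumption and found a further contribution from the curvature and the second fundamental form. We use this term in the form obtained by Br\"uning and Ma \cite{bm1}, \cite{bm2}; see \cite{mhs} for the discrepancy between the two formulas. Further extensions allow singularities of a prescribed shape, such as cones and wedges \cite{ars}, \cite{hs}, \cite{lu}.

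In these results the metric is smooth, or smooth away from a model singularity. Yet the spectrum and the R-torsion both make sense for any bounded measurable metric (cf.\ \cite{te}). One may therefore ask how much smoothness the relation between them requires. The usual definition of $\det\Delta_p$ involves heat coefficients of weight up to $n$ in the derivatives of the metric, which suggests an answer growing with $n$. We show that fewer than two derivatives suffice in every dimension, and we find the exact thresholds. To our knowledge, neither a positive result at this regularity nor a counterexample with a H\"older metric was known.

To state the results, let $X$ be a closed smooth manifold of dimension $n\ge3$. Let $F$ be a flat bundle on $X$ with a smooth Hermitian metric; we call $F$ unitary if this metric is parallel. Fix $1<\alpha<2$ and $0<\gamma<1$, and write $C^\alpha=C^{1,\alpha-1}$. We consider pairs $(M,g)$, where $g$ is a $C^\alpha$ metric on $X$ and
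\[ M=\{u\ge0\},\qquad u\in C^{1,\gamma}(X),\qquad |u|+|du|>0 . \]
Every compact manifold with $C^{1,\gamma}$ boundary arises in this way, and $M=X$ is allowed. A family of pairs is {\em bounded} if $u$ and $g$ are bounded in these norms and $|u|+|du|$ and $g$ are uniformly positive. A sequence of pairs {\em converges} if it is bounded and $u$ and $g$ converge in $C^1$. Every pair is a limit of smooth ones.

Let $\Delta_p$ be the Laplacian on $F$-valued $p$-forms on $M$ with the absolute boundary condition. Set
\[ \theta(t)=\sum_p(-1)^pp\,\Tr e^{-t\Delta_p},\qquad
\zeta(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}(\theta(t)-\theta(\infty))\,dt , \]
and $\log T=\frac12\zeta'(0)$ whenever $\zeta$ has a meromorphic continuation which is regular at $0$. Finally put
\[ k=\lceil n/2\rceil,\qquad \alpha_n=2-\frac1k,\qquad \gamma_n=1-\frac1n . \]

\begin{theo}\label{mt}
Let $\alpha>\alpha_n$ and $\gamma>\gamma_n$. There is $\kappa>0$ such that
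\begin{equation}\label{exp}
\theta(t)=a\,t^{-1/2}+b+O(t^\kappa),\qquad 0<t\le1,
\end{equation}
uniformly on bounded families. Hence $T$ is defined. The quantities $a$, $b$ and $\log T$ are continuous along convergent sequences. If $F$ is unitary, then
\begin{equation}\label{cm}
\log(T/\tau)={\rm rank}\,F\,\Big(\frac{\log2}{4}\,\chi(\pt M)+{\cal B}(M,g)\Big),
\end{equation}
where ${\cal B}$ is the unique continuous extension of the Br\"uning-Ma boundary integral. In particular $T=\tau$ if $M$ is closed. If $g$ is smooth and flat near $M$, then
\begin{equation}\label{flat}
\log(T/\tau)=\beta_n\,{\rm rank}\,F\;\chi(M),
\end{equation}
where $\beta_n$ is the value of $\log(T/\tau)$ for the Euclidean ball with trivial coefficients.
\end{theo}

On closed manifolds, an integral condition is enough.

\begin{theo}\label{sob}
Let $M$ be closed of dimension $n=2k-1$, let $F$ be unitary, and let $g$ be a metric of class $W^{\sigma,k}$ with $\sigma>n/k$. Then (\ref{exp}) holds and $T=\tau$. This covers all metrics of class $W^{2,p}$ with $p>n/2$, and of class $H^s$ with $s>n/2$.
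\end{theo}

The exponents cannot be lowered, and the obstruction is not merely that $T$ might be undefined.

\begin{theo}\label{sharp}
Let $F$ be unitary. In each of the following examples, $\zeta$ is meromorphic for $\Re s>-1/8$ and regular at $0$.

(a) If $n$ is odd, every closed $n$-manifold has a metric which is $C^\alpha$ for all $\alpha<\alpha_n$, is smooth outside one point, and has $T\ne\tau$. If $n$ is even, the product of such an $(n-1)$-manifold with $[0,1]$ has a metric which is $C^\alpha$ for all $\alpha<\alpha_n$ and has $T\neq\tau$, although $T=\tau$ for all smooth product metrics.

(b) Every smooth compact domain in $\R^n$ can be perturbed to a domain which violates (\ref{flat}), and whose boundary is $C^{1,\gamma}$ for all $\gamma<\gamma_n$ and smooth outside one point.

In all cases, the absolute value of the error in $\log(T/\tau)$ can be any prescribed positive number.
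\end{theo}

\Rk In dimension three the thresholds are $C^{3/2}$ for the metric and $C^{1,2/3}$ for the boundary, and $\beta_3=\frac12\log2+\frac14$ by \cite{mhs}. We do not decide the endpoint cases $\alpha=\alpha_n$ and $\gamma=\gamma_n$.

\Rk The first part of Theorem \ref{mt} holds for every flat bundle. It shows that the Ray-Singer metric of a rough pair is the limit of those of its smoothings, so M\"uller's theorem for unimodular bundles \cite{mu2} also extends. The relative boundary condition follows by Hodge duality. By \cite{an}, Theorem \ref{mt} applies to all limits of closed manifolds with bounded Ricci curvature, bounded diameter and injectivity radius bounded below.

\medskip
As in \cite{df}, the proof deforms the geometry and estimates the variation of $\theta$. Our deformation is smoothing, and the usual local index calculation is unavailable because there is no curvature to rescale. In its place we use two facts. First, $\theta(t)$ is a holomorphic function of the metric in the uniform norm. Second, its Taylor series at a flat metric begins only in degree about $n/2$, since a few plane waves always leave one direction untouched. Roughly speaking, for $n$ odd, a ball of radius $R$ that is within $R^\alpha$ of being flat then contributes $O(R^{\alpha k})$. There are $R^{-n}$ such balls, and $n/k=\alpha_n$.

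The use of an untouched direction goes back to Gilkey's proof of the local index theorem \cite{g1}; see \cite{gkv} for manifolds with boundary. We apply it to the Taylor coefficients of the full heat trace, rather than to heat invariants. For smooth closed manifolds, the form of (\ref{exp}) is known from \cite{bz}, \cite{dm}. Smoothing one scale at a time, and testing sharpness with lacunary oscillations, are familiar from work on Onsager's conjecture \cite{cet} and on distributional Jacobians \cite{bn}. The exponent $1-1/n$ also occurs in \cite{bn}.

\section{Analytic torsion for rough data}

In this section we define the two torsions for rough pairs and record the facts about smooth pairs that we shall quote.

\subsection{The absolute complex}

Give $d$ its maximal domain in $L^2(M;\Lambda^*M\otimes F)$, and set $\Delta=(d+d^*)^2$. For smooth pairs this is the Laplacian with the absolute boundary condition. The closed operator $d$ does not depend on the metrics and is preserved by $C^1$ diffeomorphisms. Since $M$ is $C^1$ diffeomorphic to a smooth manifold, $d$ has closed range and cohomology $H^*(M;F)$. The R-torsion $\tau$ is that of the absolute cochain complex, with the $L^2$ inner product on cohomology.

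Let $L_p$ be the restriction of $d^*d$ to $(\ker d)^\perp$ in degree $p$. Then
\begin{equation}\label{L}
\theta(t)-\theta(\infty)=-\sum_p(-1)^p\,\Tr e^{-tL_p}.
\end{equation}
The eigenvalues of $L_p$ are the min-max values of $\|d\omega\|^2/{\rm dist}(\omega,\ker d)^2$. So if the $L^2$ norm changes by a factor in $[C^{-1},C]$, they change by a factor in $[C^{-4},C^4]$ (cf.\ \cite{do}).

If $u_i\to u$ in $C^1$, then sliding along a vector field transverse to $\pt M$ gives diffeomorphisms $M\to M_i$ which tend to the identity in $C^1$. We identify the bundles by parallel transport. Thus, along a convergent sequence of pairs,
\begin{equation}\label{conv}
\theta_i(t)\to\theta(t),\qquad\tau_i\to\tau,\qquad |\theta_i(t)-\theta(\infty)|\le Ce^{-ct}\quad(t\ge1).
\end{equation}
Bounded families are precompact in $C^1$, so Weyl's law also gives the uniform bound
\begin{equation}\label{weyl}
\Tr(1+t\Delta)^{-n}\le Ct^{-n/2},\qquad t\le1 .
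\end{equation}

\subsection{The smooth case}

We say that smooth data have {\em bounded geometry with $V$ charts} if $M$ is covered by $V$ coordinate balls or half balls of radius $1$ with the following property. They extend to charts of radius $2$ in which $g$, the Hermitian metric in a parallel frame, and their inverses lie in a fixed bounded subset of $C^\infty$. The classical heat expansion \cite{gr}, \cite{se}, \cite{g2} then reads
\begin{equation}\label{heat}
\theta(t)=\sum_{p=-n}^{N-1}a_pt^{p/2}+O(Vt^{N/2}),\qquad t\le1 .
\end{equation}
The constant depends only on $N$ and the bounded subset, because the parametrix is built locally from finitely many derivatives. The coefficient $a_p$ is the integral of universal polynomial invariants, of weight $n+p$ on $M$ and of weight $n+p-1$ on $\pt M$.

For smooth pairs and unitary $F$, formula (\ref{cm}) is the theorem of \cite{c}, \cite{mu1}, \cite{l}, \cite{v}, \cite{bm1}, \cite{bm2}. In that case ${\cal B}$ is the integral over $\pt M$ of a universal polynomial of weight $n-1$ in the curvature and the second fundamental form $S$. It vanishes for a product collar. If $g$ is flat, the integrand is a constant multiple of $\det S$, and the Gauss-Bonnet-Chern theorem gives (\ref{flat}).

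Replacing $g$ by $\lambda^2g$ adds $\zeta(0)\log\lambda$ to $\log T$ and leaves the right side of (\ref{cm}) unchanged. Hence, for smooth pairs and unitary $F$, the number $\zeta(0)$ depends only on the Betti numbers.

\section{The Uniform Structure of the Heat Trace}

This section contains three estimates, none of which involves derivatives of the metric.

\subsection{Holomorphic dependence}

Fix a smooth compact Riemannian manifold with a flat Hermitian bundle. A change of the two metrics replaces the $L^2$ product by $(A\,\cdot,\cdot)$, where $A$ is a degree preserving bundle endomorphism. Write $\theta_A$ for the resulting trace and $\Trs$ for the supertrace.

\begin{lem}\label{hol}
There are $c,C>0$ such that, for all $t>0$, the function $A\mapsto\theta_A(t)-\theta(\infty)$ extends holomorphically to all continuous, not necessarily Hermitian, $A$ with $\|A-1\|_\infty<c$. It is bounded there by $Ct^{-n/2}$. Its differential at $A=1$ is
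\begin{equation}\label{var}
W(\dot A)=-t\,\Trs(\dot A\,\Delta e^{-t\Delta}).
\end{equation}
\end{lem}

\Pf Fix a degree $p$. Write $L=L_p$, let $P$ be the orthogonal projection onto $(\ker d)^\perp$, and write $d=UL^{1/2}$ on this space, with $U$ isometric. For positive $A$, the quotient norm on $L^2/\ker d\cong(\ker d)^\perp$ is given by $Q=(PA^{-1}P)^{-1}$. With $B=U^*AU$, the operator $L_A$ corresponding to $L_p$ therefore satisfies
\[ (L_A+\lambda)^{-1}=(L^{1/2}BL^{1/2}+\lambda Q)^{-1}Q . \]
Put $G=(L+|\lambda|)^{-1/2}$. Then
\[ G(L^{1/2}BL^{1/2}+\lambda Q)G=(L+\lambda)G^2+O(\|A-1\|_\infty). \]
For $|\arg\lambda|\le3\pi/4$, the inverse of $(L+\lambda)G^2$ is bounded by an absolute constant. So the resolvent extends holomorphically to a fixed ball about $A=1$, where it has the form $G\,O(1)\,G$. By Weyl's law and H\"older's inequality for Schatten norms, its $n$-th power has trace norm at most $C|\lambda|^{-n/2}$. Now use
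\[ \Tr e^{-tL_A}=\frac{(n-1)!}{2\pi i\,t^{n-1}}\int e^{t\lambda}\,\Tr(L_A+\lambda)^{-n}\,d\lambda , \]
on a contour consisting of an arc of $|\lambda|=1/t$ and the rays $\arg\lambda=\pm3\pi/4$. Together with (\ref{L}), this gives the extension and the bound.

Let $\omega_i$ be an orthonormal eigenbasis of $L$, with eigenvalues $\lambda_i$. Since $\dot Q=P\dot AP$, the differential of $\Tr e^{-tL_A}$ is
\[ -t\sum_i\lambda_ie^{-t\lambda_i}\big((\dot AU\omega_i,U\omega_i)-(\dot A\omega_i,\omega_i)\big). \]
Summing over $p$ gives (\ref{var}).\qed

Formula (\ref{var}) is the variation formula of \cite{rs}, \cite{c}. It also applies to a moving domain, after pulling back by the flow of a vector field $Z$. The variation is then the Lie derivative along $Z$ of the two metrics. By diffeomorphism invariance, $W$ depends only on the normal component of $Z$ along $\pt M$.

\subsection{Locality}

\begin{lem}\label{loc}
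Suppose that $\dot A$ is a variation on two smooth manifolds, and that the $R$-neighborhoods of its support are isometric, compatibly with the boundaries and the flat Hermitian bundles. Then, for $t\le R^2$ and every $N$,
\[ |W(\dot A)-W'(\dot A)|\le C_N\|\dot A\|_\infty\Big(\frac{\sqrt t}R\Big)^N\big(\Tr(1+t\Delta)^{-n}+\Tr(1+t\Delta')^{-n}\big). \]
\end{lem}

\Pf We use finite propagation speed, as in \cite{cgt}. By cutting off the Fourier transform, write $x^2e^{-x^2}=f_1(x)+f_2(x)$. Here $f_1$ is even, $\hat f_1$ is supported in $|s|\le R/(2\sqrt t)$, and $|f_2(x)|\le C_N(\sqrt t/R)^N(1+x^2)^{-n}$. The supertraces of $\dot Af_1(\sqrt{t\Delta})$ on the two manifolds coincide, and the bound on $f_2$ gives the rest.\qed

\subsection{Patching expansions}

Let $I_i=[2^{-i-2},2^{-i}]$.

\begin{lem}\label{patch}
Let $0<\kappa<1/2$, and let $E$ be a function on $(0,1]$ with $|E(t)|\le C_0$ for $\sqrt t\ge2^{-i_0-2}$. Suppose that for each $i\ge i_0$ there is a linear combination $P_i$ of the powers $t^{p/2}$, $-n\le p\le N$, such that $|E-P_i|\le C_0t^\kappa$ for $\sqrt t\in I_i$. Then
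\[ E(t)=\sum_{p=-n}^0e_pt^{p/2}+O(t^\kappa), \]
with coefficients and remainder bounded in terms of $C_0,i_0,n,N,\kappa$. If a sequence of functions satisfies these hypotheses uniformly and converges pointwise, then the coefficients converge to those of the limit.
\end{lem}

\Pf On $I_i\cap I_{i+1}$ we have $P_i-P_{i+1}=O(2^{-2i\kappa})$. Rescale this interval to unit size and use the equivalence of norms on a finite dimensional space. The coefficient of $t^{p/2}$ in $P_i-P_{i+1}$ is then $O(2^{i(p-2\kappa)})$.

For $p\le0$, the coefficients of $P_i$ therefore converge to some $e_p$, at this rate. For $p\ge1$, they are themselves $O(2^{i(p-2\kappa)})$. This proves the expansion. The last assertion follows from the boundedness and uniqueness of the coefficients.\qed

\section{Cancellation}

\subsection{The model problem}

There are two models. The first is the unit torus $\R^n/\Z^n$, for which we put $D=n$. The second is the slab $\R^{n-1}/\Z^{n-1}\times[0,1]$, for which we put $D=n-1$. Let $y$ be the coordinate on the $D$-torus and $x$ the coordinate on $[0,1]$. We consider the Riemannian metrics
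\begin{equation}\label{model}
g=|dy|^2+h\qquad\mbox{and}\qquad g=|dy|^2+(dx+d\varphi)^2+h
\end{equation}
respectively, and the Hermitian metric $1+v$ on a trivial flat bundle. The function $\varphi$ describes a displacement of the boundary; on the torus it is absent. By Lemma \ref{hol}, $\theta(t)$ is holomorphic in $(\varphi,v,h)$ on a ball of $C^1\times C^0\times C^0$ which does not depend on $t$.

\begin{prop}\label{canc}
The term in the Taylor series of $\theta(t)$ at $0$ which has degree $i$ in $(\varphi,v)$ and degree $j$ in $h$ vanishes whenever $0<i+2j\le D$.
\end{prop}

\Pf This term is a bounded multilinear form. By density, it suffices to evaluate it on arguments of the form
\[ \varphi=e^{2\pi\sqrt{-1}\,p\cdot y}\varphi_0(x),\qquad v=e^{2\pi\sqrt{-1}\,p\cdot y}v_0(x),\qquad h=e^{2\pi\sqrt{-1}\,p\cdot y}h_0(x)\,\omega\otimes\omega . \]
Here $p\in\Z^D$, the functions $\varphi_0,h_0$ are smooth and real, $v_0$ is smooth and Hermitian, and $\omega$ is a constant real covector.

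By translation invariance, the value is zero unless the $i+j$ frequencies $p$ add up to zero. If they do, then the frequencies and the $y$-components of the $j$ covectors span a space of dimension at most
\[ (i+j-1)+j<D . \]
Choose a unit vector $w\in\R^D$ orthogonal to this space.

Consider the real vector space spanned by the cosine and sine parts of our arguments. All data in this space are invariant along $w$, and the metrics have the form $(w^*)^2+g'$ with $g'(w,\cdot)=0$. So they are locally products with a line tangent to the boundary. The operator $\hat c(w)=w^*\wedge+i_w$ is an odd involution. It preserves the boundary condition, commutes with $\Delta$, and commutes with $\dot A$ for every variation within this space. Conjugation by an odd involution reverses the sign of a supertrace, so (\ref{var}) vanishes.

Thus $\theta(t)$ is constant near $0$ on this real space. The multilinear form therefore vanishes on its complexification, which contains our arguments.\qed

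We now transfer this to a manifold. An {\em $R$-chart of size $(\xi,\eta)$} is a coordinate ball or half ball of radius $4R$ on which the data have the model form (\ref{model}), with
\[ |d\varphi|+|\varphi|/R+|v|\le\xi,\qquad|h|\le\eta . \]
We put $D=n$ for a ball and $D=n-1$ for a half ball. A variation has {\em relative size $\mu$} if it is supported within radius $R$ and $(\dot\varphi,\dot v,\dot h)$ satisfies these bounds multiplied by $\mu$. Set
\[ \Pi_D(\xi,\eta)=\max\{\xi^i\eta^j:\ i+2j=D+1\mbox{ or }D+2\}. \]

\begin{coro}\label{ball}
On a smooth manifold satisfying (\ref{weyl}), consider a variation of relative size $\mu$ in an $R$-chart of sufficiently small size $(\xi,\eta)$. For $t\le R^2\le1$,
\[ |W|\le C\mu\Big(\frac R{\sqrt t}\Big)^n\Pi_D(\xi,\eta)+C_N\,\mu\,t^{-n/2}\Big(\frac{\sqrt t}R\Big)^N . \]
\end{coro}

\Pf Cut off $\varphi,v,h$ outside radius $3R$, dilate by $1/(10R)$, and place the result in the model. By Lemma \ref{loc}, the resulting change in $W$ is bounded by the second term.

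In the model, apply Cauchy's estimates to $\theta$ at time $t/(10R)^2$, evaluated at
\[ \Big(\frac{z_1}\xi\big(\varphi+\frac{z_0}\mu\dot\varphi\big),\ \frac{z_1}\xi\big(v+\frac{z_0}\mu\dot v\big),\ \frac{z_2}\eta\big(h+\frac{z_0}\mu\dot h\big)\Big), \]
for $|z_0|\le1$ and $|z_1|,|z_2|\le c$. If $\xi$ or $\eta$ is zero, omit that variable. Differentiate in $z_0$ at $0$, and put $z_1=\xi$, $z_2=\eta$. By Proposition \ref{canc},
\[ |W|\le C\mu\Big(\frac R{\sqrt t}\Big)^n\sum_{i+2j>D}(\xi/c)^i(\eta/c)^j . \]
Every monomial in the sum is divisible by one occurring in $\Pi_D$. So the sum is at most $C\Pi_D$ when $\xi$ and $\eta$ are small.\qed

\subsection{Smoothing the metric and the boundary}

Let $(M,g)$ range over a bounded family. Mollify $g$ and $u$ at scale $r$ in the charts of a fixed atlas, with an even kernel, and glue by a fixed partition of unity. For $0<r\le r_0$ this gives smooth pairs $(M_r,g_r)$, with $M_r=\{u_r\ge0\}$. They form a bounded family and converge to $(M,g)$. The standard estimates are
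\begin{equation}\label{moll}
\|r\pt_rg_r\|_{C^0}\le Cr^\alpha,\qquad\|r\pt_ru_r\|_{C^j}\le Cr^{1+\gamma-j}\quad(j=0,1),
\end{equation}
together with $\|g_r\|_{C^j}\le C_jr^{\alpha-j}$ and $\|u_r\|_{C^j}\le C_jr^{1+\gamma-j}$ for $j\ge2$. In particular, $(M_r,r^{-2}g_r)$ has bounded geometry with $O(r^{-n})$ charts.

Write $\theta_r$ for the trace of $(M_r,g_r)$, and put
\[ \delta=\min\big\{k(\alpha-\alpha_n),\ n\min(\gamma,\alpha/2)-(n-1)\big\}. \]
Since $\alpha_n/2\ge\gamma_n$, the hypotheses of Theorem \ref{mt} give $\delta>0$.

\begin{prop}\label{comp}
For $\sqrt t\le R\le r_0$,
\[ |\theta(t)-\theta_R(t)|\le C\Big(\frac R{\sqrt t}\Big)^nR^\delta+C_NR^{-n}t^{-n/2}\Big(\frac{\sqrt t}R\Big)^N . \]
\end{prop}

\Pf Let $0<r\le R$ and $\mu=(r/R)^\gamma$. We show that $|r\pt_r\theta_r(t)|$ is at most $\mu$ times the right side. Integration against $dr/r$, together with (\ref{conv}), then proves the proposition.

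Cover $M_r$ by $O(R^{-n})$ interior balls of radius $R$, with centers at distance at least $10R$ from $\pt M_r$, and by $O(R^{1-n})$ balls of radius $20R$ centered on $\pt M_r$. Take a subordinate partition of unity with $|d\psi|\le C/R$. Use it to split both the variation $r\pt_rg_r$ of the metric and the normal velocity of the boundary.

Near each ball, make a quadratic change of coordinates after which $g_r$ agrees to first order at the center with the Euclidean metric $g_E$. Its coefficients are bounded, because $g_r$ is bounded in $C^1$. Choose a parallel frame of $F$ which is orthonormal at the center. On any fixed multiple of the ball we have
\begin{equation}\label{chart}
|g_r-g_E|\le CR^\alpha,\quad|\pt g_r|\le CR^{\alpha-1},\quad|v|\le CR,\quad|\pt v|\le C .
\end{equation}

{\em Interior balls.} Here we have an $R$-chart of size $(CR,CR^\alpha)$. By (\ref{moll}), the variation $\dot h=\psi\,r\pt_rg_r$ has relative size $C\mu$.

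Suppose that $i+2j>n$. If $n=2k-1$, then $i+\alpha j\ge\alpha k$. If $n=2k$, then either $i\ge1$ or $j\ge k+1$, and in both cases $i+\alpha j\ge1+\alpha k$. For either parity, the lower bound equals $n+k(\alpha-\alpha_n)$. Hence $\Pi_n\le CR^{n+\delta}$.

{\em Boundary balls.} After a rotation, $M_r$ is given by $x\ge f(y)$, where $|df|+|f|/R\le CR^\gamma$. Pull back by $(y,x)\mapsto(y,x+f(y))$. The metric takes the form (\ref{model}), with $\varphi=f$ and with $h$ the pullback of $g_r-g_E$. This is a chart of size $(CR^\gamma,CR^\alpha)$, at a scale comparable to $R$. As before, $\psi\,r\pt_rg_r$ has relative size $C\mu$.

The corresponding part of the motion of the boundary is generated by $Z=\dot\varphi\,\pt_x$, where
\[ \dot\varphi(y,x)=-\varrho(x/R)\,\frac{\psi\,r\pt_ru_r}{\pt_xu_r}\Big|_{(y,0)} \]
and $\varrho$ is a cutoff equal to $1$ near $0$. The denominator is bounded away from zero and has derivative $O(r^{\gamma-1})$. So (\ref{moll}) gives $|\dot\varphi|\le Cr^{1+\gamma}$ and $|d\dot\varphi|\le Cr^\gamma$.

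The Lie derivative of $(dx+d\varphi)^2$ along $Z$ is exactly its variation in the direction $\dot\varphi$. By (\ref{chart}), the remaining terms satisfy
\[ |{\cal L}_Zh|\le C\big(r^{1+\gamma}R^{\alpha-1}+r^\gamma R^\alpha\big)\le C\mu R^\alpha,\qquad|Zv|\le Cr^{1+\gamma}\le C\mu R^\gamma . \]
Hence this variation also has relative size $C\mu$. Finally,
\[ \Pi_{n-1}\le CR^{n\min(\gamma,\alpha/2)}\le CR^{n-1+\delta}. \]

Apply Corollary \ref{ball} to every ball and add the results.\qed

\subsection{Proof of Theorems \ref{mt} and \ref{sob}}

{\em Proof of Theorem \ref{mt}.} Choose $\epsilon>0$ with $\delta(1-\epsilon)-n\epsilon\ge\delta/2$. For $\sqrt t\in I_i$ and $i$ large, let $R=2^{-i(1-\epsilon)}$. Proposition \ref{comp}, with $N$ large, gives $\theta(t)-\theta_R(t)=O(t^{\delta/4})$.

Now apply (\ref{heat}) to $(M_R,R^{-2}g_R)$. It shows that $\theta_R$ is a Laurent polynomial in $\sqrt t$, up to an error $O(R^{-n}(\sqrt t/R)^N)$. This error is $O(\sqrt t)$ for a fixed large $N$. By Lemma \ref{patch}, with $\kappa=\min(\delta,1)/4$,
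\begin{equation}\label{pre}
\theta(t)=\sum_{p=-n}^0a_pt^{p/2}+O(t^\kappa)
\end{equation}
uniformly on bounded families. The $a_p$ are continuous along convergent sequences.

To see that $a_p=0$ for $p<-1$, we may therefore assume that the pair is smooth. The charts constructed above then have size $(CR,CR^2)$. The variation $\dot g=g$ has $W=-t\pt_t\theta$, and its pieces $\psi g$ have relative size $CR^{-2}$. We have $\Pi_n\le CR^{n+1}$ and $\Pi_{n-1}\le CR^n$. So Corollary \ref{ball}, with $R=t^{(1-\epsilon)/2}$, gives
\[ |t\pt_t\theta|\le C(R/\sqrt t)^nR^{-1}\le Ct^{-1/2-n\epsilon/2}. \]
Since $\epsilon$ is arbitrary, (\ref{pre}) reduces to (\ref{exp}).

It follows that $\zeta$ is meromorphic for $\Re s>-\kappa$ and regular at $0$, with
\begin{align*}
\zeta'(0)={}&\int_0^1\big(\theta(t)-at^{-1/2}-b\big)\frac{dt}t+\int_1^\infty(\theta(t)-\theta(\infty))\frac{dt}t\\
&-2a-\Gamma'(1)\,(b-\theta(\infty)).
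\end{align*}
By (\ref{conv}), the uniformity of (\ref{exp}) and dominated convergence, $\log T$ is continuous along convergent sequences. So is $\log\tau$. The smooth case of (\ref{cm}) now shows that ${\cal B}$ has a continuous extension and that (\ref{cm}) holds for it. For (\ref{flat}), smooth only the boundary and pass to the limit.\qed

\noindent{\em Proof of Theorem \ref{sob}.} We may assume $\sigma<2$. Put $\nu=\sigma-n/k>0$. The metric is continuous, and it lies in $W^{\sigma/2,2k}$ by the Gagliardo-Nirenberg inequality \cite{bmi}. Cover $M$ by balls $B_i$ of radius $R$ with bounded overlap. Let $e_i$ be the sum, over the charts of the atlas, of the Slobodeckij energies $[g]^k_{W^{\sigma,k}}+[g]^{2k}_{W^{\sigma/2,2k}}$ on a fixed large multiple of $B_i$. Then $\sum_ie_i\le C$. Put $\eta_i=R^\nu e_i^{1/k}$.

By Morrey's inequality, on each ball of radius $\rho\le CR$ near $B_i$, the metric is within $C\rho^\nu e_i^{1/k}$ of an affine function. Mollification reproduces affine functions. So near $B_i$ we have, for $r\le R$,
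\[ |r\pt_rg_r|\le C(r/R)^\nu\eta_i,\qquad|g_r-g|\le C\eta_i . \]
Morrey's inequality for $W^{\sigma/2,2k}$ bounds the oscillation of $g$ near $B_i$ by $C\eta_i^{1/2}$. Hence the linear part of the affine approximation at scale $R$ is $O(\eta_i^{1/2})$ there. A quadratic change of coordinates removes this linear part, with an error $O(\eta_i)$.

Since $F$ is unitary, $v=0$. Thus $g_r$ has an $R$-chart of size $(0,C\eta_i)$ at $B_i$, in which the variation has relative size $C(r/R)^\nu$. Moreover,
\[ \sum_i\Pi_n(0,C\eta_i)=C\sum_i\eta_i^k\le CR^{k\nu}. \]
This proves Proposition \ref{comp} with $\delta=k\nu$, uniformly for $g$ and its mollifications. The rest of the preceding proof applies unchanged. The last assertion of the theorem is the Sobolev embedding theorem.\qed

\section{Sharpness of the Exponents}

We prove the two parts of Theorem \ref{sharp} together. In case (a) we take $n$ odd, $D=n$ and $q=k$. In case (b) we take $D=n-1$ and $q=n$. Thus $D/q$ is $\alpha_n$ or $\gamma_n$ respectively, and $q$ is the lowest degree allowed by Proposition \ref{canc}.

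\subsection{The periodic model}

A {\em profile} is a smooth symmetric tensor $h_0$ in case (a), or a smooth function $f_0$ in case (b), with compact support in $(0,1)^D$. A {\em cell of size $r$ and amplitude $z$} is a translate of the metric $g_E+zh_0(y/r)$, or of the boundary $x=zrf_0(y/r)$, over a cube of side $r$.

Let $Y_K(z)$ be the model dilated by an integer $K$, with the torus, or the lower boundary of the slab, filled by $K^D$ cells of size $1$ and amplitude $z$. Give it the trivial bundle of the same rank as $F$, and put
\[ \Theta_K(z,t)=K^{-D}\big(\theta_{Y_K(z)}(t)-\theta_{Y_K(0)}(t)\big). \]
After dilation by $1/K$, the perturbation has norm $O(|z|)$ in the space of Section 4.1. By Lemma \ref{hol} and Proposition \ref{canc}, there is a function $m_K$ such that, for $|z|\le c$ and $t>0$,
\begin{equation}\label{taylor}
|m_K(t)|\le CKt^{-n/2},\qquad|\Theta_K(z,t)-z^qm_K(t)|\le C|z|^{q+1}Kt^{-n/2}.
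\end{equation}

\begin{lem}\label{per}
The limit $m=\lim m_K$ exists, and for $K\ge10\max(1,\sqrt t)$,
\begin{equation}\label{mK}
|m(t)-m_K(t)|\le C_N(1+Kt^{-n/2})(\sqrt t/K)^N .
\end{equation}
We have $m(t)=O(t^{-9/10})$ as $t\to\infty$. As $t\to0$, the function $m$ has an asymptotic expansion in the powers $t^{p/2}$, $p\ge-1$. For a suitable profile, the coefficient of $t^{-1/2}$ is not zero.
\end{lem}

\Pf By symmetry, $\pt_z\Theta_K$ is the value of $W$ on the variation of a single cell. For $K\le K'\le2K$ and real $z$, Lemma \ref{loc} therefore gives
\[ |\Theta_K-\Theta_{K'}|\le C_N|z|(\sqrt t/K)^{Nq}. \]
Combine this with (\ref{taylor}) at $z=c(\sqrt t/K)^N$. This bounds $|m_K-m_{K'}|$ by the right side of (\ref{mK}). Summing over dyadic values of $K$ gives the limit and (\ref{mK}).

For large $t$, take $K\approx10t^{3/5}$ in (\ref{taylor}) and (\ref{mK}). Since $n\ge3$, this gives the stated decay.

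For small $t$, we have $m-m_{10}=O(t^\infty)$. By (\ref{heat}) and (\ref{exp}), $\Theta_{10}$ has an expansion starting with $t^{-1/2}$. It is uniform in $z$, and its coefficients are smooth in $z$. The remainder is $O(t^{N/2})$, and its $z$-derivatives are $O(t^{-n/2})$ by Lemma \ref{hol}. Interpolating between these bounds, with $N$ arbitrary, shows that the expansion may be differentiated in $z$. This gives the expansion of $m$. Its first coefficient is a nonzero multiple of $\pt_z^qa|_{z=0}$, where $a$ is the coefficient in (\ref{exp}). The lower derivatives of $a$ vanish.

Suppose that $\pt_z^qa|_{z=0}=0$ for every profile. Let ${\cal P}$ be the Euler-Lagrange expression of the local functional $a$, regarded as a functional of the metric in case (a), and of the boundary of a flat domain in case (b). By polarization, the value of ${\cal P}$ on a cell of amplitude $z$ is $O(z^q)$ at each point.

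On the other hand, ${\cal P}$ is a universal expression of weight $n-1$. At a point where the profile vanishes to second order, it is a polynomial in the derivatives of order $j\ge2$ of the perturbation. These have weight $j$ in case (a) and weight $j-1$ in case (b). So at such a point ${\cal P}$ is a polynomial in $z$ of degree at most $q-1$, and hence vanishes. Every germ of a metric, or of a hypersurface, can be put in this form. Therefore ${\cal P}\equiv0$, and $a$ is invariant under deformations.

This is false, by the product formula
\begin{equation}\label{prod}
\theta_{M\times M'}=\chi(M')\,\theta_M+\chi(M)\,\theta_{M'},
\end{equation}
where $\chi$ is the Euler characteristic with coefficients. A circle of length $L$ has $a=-L/\sqrt{4\pi}$. In case (a), it follows that $a(S^{n-1}\times S^1)$ depends on $L$. In case (b), take a smooth Euclidean domain with a cylindrical part $B^{n-1}\times[0,1]$, and lengthen that part by $L$. By locality, $a$ changes by $a(B^{n-1}\times S^1)\ne0$.\qed

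We fix such a profile from now on.

\subsection{The construction}

Start with a smooth metric which is Euclidean near a point, or with a smooth domain whose boundary is a hyperplane near a point. This can be arranged by a small smooth deformation. Take the point as the origin. Let $\lambda>0$, let $d\ge1$ be an integer, and set
\[ r_j=2^{-j},\qquad K_j=\lfloor2^jj^{-3}\rfloor,\qquad c_j=\lambda j^{d-1},\qquad z_j=(c_jK_j^{-D})^{1/q}. \]
For $j\ge j_0$, with $j_0$ large, let $Q_j\subset\R^D$ be the cube of side $s_j=K_jr_j\approx j^{-3}$ with a corner at $(1/j,0,\dots,0)$. Its distance from the other cubes is at least $cj^{-2}$. {\em Level $j$} consists of $K_j^D$ cells of size $r_j$ and amplitude $z_j$ filling $Q_j$.

For $J\le\infty$, let $\theta_J$, $\zeta_J$, $\tau_J$ refer to the geometry containing the levels $j_0\le j\le J$. It is smooth for finite $J$, and smooth off the origin for $J=\infty$.

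The amplitude $z_j$ is at most $r_j^{D/q}$ times a power of $j$. The $C^\alpha$ norm of level $j$ is $O(z_jr_j^{-\alpha})$ in case (a), and its $C^{1,\gamma}$ norm is $O(z_jr_j^{-\gamma})$ in case (b). These norms are summable for $\alpha<\alpha_n$ and $\gamma<\gamma_n$. So the limit has the regularity claimed in Theorem \ref{sharp}, and (\ref{conv}) and (\ref{weyl}) apply. Since $D/q\ge2/3$, we may also assume $z_j\le r_j^{1/2}$.

\begin{prop}\label{levels}
The functions
\[ E_J(t)=\theta_J(t)-\sum_{j_0\le j\le J}c_j\,m(t/r_j^2) \]
satisfy the hypotheses of Lemma \ref{patch} with $\kappa=1/8$, uniformly in $J\le\infty$.
\end{prop}

\Pf They are uniformly bounded away from $t=0$, by the decay of $m$. Let $\ell=\sqrt t\in I_i$ with $i$ large, and put $\epsilon=1/(10n)$ and $R=2^{-i(1-\epsilon)}$. We divide the levels into three groups.

{\em Levels with $r_j>R$.} The geometry containing only these levels has, after dilation by $1/R$, bounded geometry with $O(R^{-n})$ charts. By (\ref{heat}), its trace is a Laurent polynomial in $\ell$, of fixed degree, up to $O(\ell)$. By Lemma \ref{per}, the same holds for the sum of the corresponding terms $c_jm(t/r_j^2)$.

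It remains to show that, over the other levels,
\begin{equation}\label{err}
\sum_j\big|\theta_j(t)-\theta_{j-1}(t)-c_jm(t/r_j^2)\big|=O(\ell^{1/4}).
\end{equation}

{\em Levels with $r_j<\ell^{2n+2}$.} By (\ref{var}) and (\ref{weyl}), $|\theta_j-\theta_{j-1}|\le Cz_j\ell^{-n}$. Also $|c_jm(t/r_j^2)|\le Cc_j(r_j/\ell)^{9/5}$. Both bounds sum to $O(\ell)$.

{\em Levels with $\ell^{2n+2}\le r_j\le R$.} Here $j=O(\log(1/\ell))$, so the cube $Q_j$ is much farther than $R$ from all other levels. Raise its amplitude from $0$ to $z_j$, and split the variation of $\theta$ into the contributions of the cells. Let $K=\lceil10R/r_j\rceil$. Note that $K(r_j/\ell)^n\le C(R/\ell)^n$.

Consider first a cell at distance more than $5R$ from $\pt Q_j$. Compare it, by Lemma \ref{loc}, with a cell of $Y_K$ dilated by $r_j$. Its contribution is $\Theta_K(z_j,t/r_j^2)+O(\ell^\infty)$. The number of cells is bounded by a fixed power of $1/\ell$, so these errors sum to $O(\ell^\infty)$.

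The remaining cells can be grouped into $O((s_j/R)^{D-1})$ blocks of diameter $O(R)$. Each block lies in a chart of size $(0,Cz_j)$ in case (a), or $(Cz_j,0)$ in case (b), and its variation has relative size $C/z_j$. By Corollary \ref{ball}, each block contributes $O((R/\ell)^nz_j^q)+O(\ell^\infty)$. Since $z_j^q=c_j(r_j/s_j)^D$, the total is
\[ O\big(c_j(R/s_j)(R/\ell)^n\big). \]
There are $O(K_j^DR/s_j)$ of these cells. By (\ref{taylor}), replacing the contribution of each by $\Theta_K(z_j,t/r_j^2)$ causes an error of the same order.

Finally, (\ref{taylor}) and (\ref{mK}) give
\[ K_j^D\,\Theta_K(z_j,t/r_j^2)=c_jm(t/r_j^2)+O\big(c_jz_j(R/\ell)^n\big)+O(\ell^\infty). \]
The factors $c_j$ and $1/s_j$, and the number of levels in this group, are bounded by powers of $\log(1/\ell)$. Moreover $z_j\le R^{1/2}$, and $R^{1/2}(R/\ell)^n=O(\ell^{1/3})$. This proves (\ref{err}).\qed

\subsection{Proof of Theorem \ref{sharp}}

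Let $\widehat m$ and $\widehat E_J$ be the Mellin transforms of $m$ and $E_J-\theta(\infty)$. By Lemma \ref{per}, $\widehat m$ converges for $1/2<\Re s<9/10$ and continues meromorphically to the left, with at most simple poles. It has a pole at $1/2$, so it is not identically zero.

For finite $J$ we have $E_J=O(t^{-1/2})$. By Proposition \ref{levels} and Lemma \ref{patch},
\[ E_J(t)=e_Jt^{-1/2}+e_J'+O(t^{1/8}) \]
uniformly in $J\le\infty$, with coefficients that converge as $J\to\infty$. For $t\ge1$ we have $E_J-\theta(\infty)=O(t^{-9/10})$, again uniformly. Hence $\widehat E_J$ continues to $-1/8<\Re s<9/10$, with at most simple poles at $0$ and $1/2$. Its Laurent coefficients at $0$ converge to those of $\widehat E_\infty$. For every $J\le\infty$,
\begin{equation}\label{mellin}
\Gamma(s)\zeta_J(s)=\widehat E_J(s)+\widehat m(s)\,G_J(s),\qquad G_J(s)=\sum_{j_0\le j\le J}c_j4^{-js}.
\end{equation}

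For finite $J$ the geometry is smooth. By Section 2.2, the numbers $\zeta_J(0)$ and $\zeta_J'(0)-2\log\tau_J$ do not depend on $J$, and by (\ref{conv}), $\tau_J\to\tau_\infty$. So the residue and the constant term of $\widehat m\,G_J$ at $0$ converge as $J\to\infty$. But $G_J(0)\to\infty$. It follows first that $\widehat m$ is regular at $0$, and then that $\widehat m(0)=0$.

The function $\widehat m$ does not depend on $d$ or $\lambda$. We may therefore choose $d$ to be the order of its zero at $0$, so that $\widehat m(s)=m_*s^d+\cdots$ with $m_*\ne0$. The series $G_\infty$ is a rational function of $4^{-s}$. It has a pole of order $d$ at $0$, with leading coefficient $\lambda(d-1)!/(\log4)^d$.

By (\ref{mellin}), $\zeta_\infty$ is meromorphic for $\Re s>-1/8$ and regular at $0$. The product $\widehat m\,G_J$ vanishes at $0$ for every finite $J$, but not for $J=\infty$. We obtain
\[ \zeta_\infty'(0)=\lim_{J\to\infty}\zeta_J'(0)+\frac{\lambda\,m_*(d-1)!}{(\log4)^d}. \]
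Thus $\log(T/\tau)$ differs from its smooth value by $\lambda m_*(d-1)!/(2(\log4)^d)$, and $\lambda>0$ is arbitrary. This proves (b), and (a) for $n$ odd.

If $n$ is even, let $M'$ be an example of dimension $n-1\ge3$, and note that $\alpha_{n-1}=\alpha_n$. Since $\chi(M')=0$, formula (\ref{prod}) shows that $M'\times[0,1]$ has the same function $\theta$ as $M'$. It also has the same R-torsion. Hence it has the same value of $\log(T/\tau)$, whereas this value is zero for every smooth metric on $M'$.\qed

\end{document}
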